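# Gapped finite-range Hamiltonians for the Laughlin, Moore–Read and Read–Rezayi series

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all integers $k\ge1$ and $M\ge0$ we construct a translation-invariant Hamiltonian for particles in a magnetic field, with two- and three-body interactions of finite range. Its zero modes are exactly the Read–Rezayi wave functions for filling $k/(Mk+2)$, multiplied by a fixed finite-range Jastrow factor. We prove a spectral gap on the plane and on large tori, uniformly in the volume and the particle number. The proof squares the Hamiltonian, as in Caputo's treatment of the Kac walk, and uses no computer.

## 1. Introduction

### The problem and previous results

Write $\Delta=\prod_{i<j}(z_i-z_j)$. A *Read–Rezayi (RR) function* is a holomorphic function $\Delta^MP$, where $P$ is holomorphic, symmetric, and zero whenever $k+1$ coordinates coincide [1]. The particles are bosons for even $M$ and fermions for odd $M$. The densest RR functions have filling $\nu=k/(Mk+2)$. The main cases are:

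- $k=1$: the Laughlin states;
- $k=2$: the Moore–Read states [2];
- $k=3$: the states associated with Fibonacci anyons.

The theory of these states assumes that each can be realized by a short-range Hamiltonian whose gap survives the thermodynamic limit. Proving this is a long-standing problem; see [3, Appendix A] for the Laughlin case. The best results I know are the following.

- Nachtergaele, Warzel and Young proved gaps for truncated Laughlin pseudopotentials in thin, effectively one-dimensional geometries [4, 5].
- In two dimensions, OpenAI [6] proved a gap for the $V_1$ pseudopotential at $\nu=1/3$, which is the case $k=M=1$. Gao [7] improved the bound from $1/25$ to $1/5$, and Scheer and Khalaf [8] gave another proof. These proofs use computer-verified certificates. Scheer and Khalaf mention the Moore–Read and Read–Rezayi states as possible extensions.

Kitaev's honeycomb model [9] realizes chiral Ising anyons through free fermions, but it is not a quantum Hall system. I know of no proof of a two-dimensional gap for a short-range model of any RR state with $k\ge2$, or of a Laughlin state with $\nu<1/3$.

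### The model

Put
$$\alpha=\frac2{k+1},\qquad c=M+\alpha,\qquad \kappa=\frac2k-\alpha,\qquad \gamma_*=\frac{\kappa}{c+\kappa}=\frac{2}{(k+1)(Mk+2)} .$$

A *profile* is a smooth, radial, nonnegative, positive definite function $b$ on $\mathbb C$, supported in a disc $\{|z|\le A\}$ with $A\ge1$, such that $\int b=\pi c$. For $R\ge1$ define
$$v=c\log|z|^2-\pi^{-1}b*\log|\cdot|^2,\qquad v_R(z)=v(z/R),\qquad b_R(z)=R^{-2}b(z/R).$$
Then $\partial\bar\partial v_R=\pi c\,\delta_0-b_R$. By Newton's theorem, $v_R(z)=0$ for $|z|\ge AR$.

Let $X$ be the plane, or a flat torus with area in $\pi\mathbb N$ and shortest period at least $4AR$. On a torus all kernels are periodized, and wave functions are sections of the magnetic line bundle. We write sections in local holomorphic frames of squared norm $e^{-|z|^2}$, and the definition of RR functions is read locally.

For $Z=(z_1,\dots,z_N)\in X^N$ set
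$$\varphi=\sum_j|z_j|^2+\sum_{i<j}v_R(z_i-z_j),$$
$$D_j=e^{-\varphi/2}\,\bar\partial_j\,e^{\varphi/2}=\bar\partial_j+\frac{z_j}2+\frac12\sum_{i\ne j}(\bar\partial v_R)(z_j-z_i),\qquad H=\sum_{j=1}^N D_j^*D_j .$$
Precisely, $H$ is the operator of the closed form $\sum_j\|D_j\psi\|^2$. The form domain consists of all $\psi\in L^2$ with exchange sign $(-1)^M$ such that each $D_j\psi$, computed off the diagonals, lies in $L^2$.

For $v=0$ this is the Landau Hamiltonian, with cyclotron energy $1$. The interaction attaches to each particle a point flux of $c$ quanta and an opposite flux spread over a disc. Particles at distance greater than $AR$ do not interact.

### The result

**Theorem.** *Let $k\ge1$, $M\ge0$ and $0<\gamma<\gamma_*$. There are a profile $b$ and a number $R_0$ such that the following hold for all $R\ge R_0$, all $X$ as above, and all $N$.*

1. *The kernel of $H$ consists of the square-integrable functions $e^{-\varphi/2}F$ with $F$ an RR function. Every RR polynomial on the plane occurs, and so does every RR function on a torus.*
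2. *The spectrum of $H$ is contained in $\{0\}\cup[\gamma,\infty)$.*

Here $\gamma_*=1/q$ for the Laughlin state at $\nu=1/q$. It is $1/6$ for the fermionic Moore–Read state at $\nu=1/2$, and $1/10$ for the $k=3$ state at $\nu=3/5$. On a torus, the kernel is isomorphic to the usual space of RR zero modes, so it has the same degeneracy.

**Scope.** These Hamiltonians are not the lowest-Landau-level pseudopotentials, and I do not prove the gap conjecture for those. The ground states carry the Jastrow factor $\prod_{i<j}e^{-v_R(z_i-z_j)/2}$. Each factor equals $1$ beyond distance $AR$ and behaves like $|z_i-z_j|^{-c}$ at short distance. The range $AR$ is large, but it is independent of $N$ and $X$. Braiding and stability under perturbations are not treated.

### Method and credit

Caputo [10] bounds the gap of a collision generator by expanding its square. Products of commuting updates become squares, and what remains involves only a few particles. See also Knabe [11].

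Here the $D_j$ commute, and the expansion is the Bochner–Kodaira identity. The remainder is the identity minus a weighted complete-graph Laplacian, so it can be negative where particles are dense. We therefore keep the squares, as is also done in [6–8]. The main work is to show that they control the local density (Sections 4–6).

Several ingredients have precedents:

- Pauli Hamiltonians with attached flux appear in [12, 13].
- Hansson and Kivelson [14] use broadly smeared flux to justify mean-field theory at a physical level of rigor.
- Weights like $v_R$ are used in interpolation theory [15].
- A real analogue of the integrability in Lemma 1 appears in [16].
- Proposition 4 is in the spirit of the incompressibility estimates of [17].

## 2. Zero modes

From now on we work with $F=e^{\varphi/2}\psi\in L^2(e^{-\varphi})$, so that $D_j$ becomes $\bar\partial_j$. We use four published facts.

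**(F1)** [18, Lemma VIII.7.3]. If $u,g\in L^2_{\rm loc}$ and $\bar\partial u=g$ off a complex hypersurface, then $\bar\partial u=g$ everywhere.

**(F2)** (Hörmander; see [18, Chapter VIII]). Let $\phi-|z|^2/r^2$ be plurisubharmonic on a polydisc. For every $\bar\partial$-closed $(0,1)$-form $g\in L^2(e^{-\phi})$ there is $u$ with $\bar\partial u=g$ and $\int|u|^2e^{-\phi}\le r^2\int|g|^2e^{-\phi}$.

**(F3)** [19]. The symmetric polynomials in $m$ variables that vanish when $k+1$ variables coincide have a homogeneous basis indexed by the partitions $\lambda_1\ge\dots\ge\lambda_m\ge0$ with $\lambda_i-\lambda_{i+k}\ge2$. The basis element for $\lambda$ has degree $|\lambda|$. So all degrees are at least
$$\sum_{i=0}^{m-1}2\lfloor i/k\rfloor\ \ge\ d(m):=m(m-k)/k .$$

**(F4)** (Mustață [20], for the braid arrangement). Let $P$ be holomorphic. For a partition of the coordinates into blocks of sizes $m_a$, not all equal to $1$, consider the subspace on which the coordinates in each block coincide. Then $|P|^2|\Delta|^{-2\alpha}$ is locally integrable if and only if $P$ vanishes along every such subspace to order greater than
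$$\sum_a\Big(\alpha\binom{m_a}2-(m_a-1)\Big)=\sum_a\frac{(m_a-1)(m_a-k-1)}{k+1}.$$

**Lemma 1.** *Let $P$ be holomorphic on $\Omega^m$, where $\Omega\subset\mathbb C$ is open. If $|P|^2|\Delta|^{-2\alpha}$ is locally integrable, then $P$ vanishes whenever $k+1$ coordinates coincide. The converse holds if $P$ is symmetric.*

*Proof.* The first claim is (F4) with one block of size $k+1$.

For the converse, expand $P$ at a point of one of the subspaces in (F4), into components homogeneous in each block. Each component is symmetric in each block and vanishes when $k+1$ variables of that block coincide. By (F3), its degree in block $a$ is at least $\max(d(m_a),0)$. For $m_a\ge2$ this exceeds $(m_a-1)(m_a-k-1)/(k+1)$. ∎

*Proof of part 1.* By (F1), the zero modes are the holomorphic $F\in L^2(e^{-\varphi})$ with exchange sign $(-1)^M$. Locally $e^{-\varphi}$ is comparable to $|\Delta|^{-2M-2\alpha}$. Hence $P=F/\Delta^M$ is locally square integrable, and so it is holomorphic. It is symmetric, and Lemma 1 shows that $F$ is an RR function.

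Conversely, every RR function is locally in $L^2(e^{-\varphi})$, by Lemma 1. This suffices on a torus. On the plane,
$$e^{-\varphi}\le C(1+|Z|)^C|\Delta|^{-2c}e^{-|Z|^2}.$$
Local integrability and scaling then give global integrability for homogeneous RR polynomials, which span all RR polynomials. ∎

## 3. Squaring the Hamiltonian

Define the effective magnetic field
$$V(x,Z)=1-\sum_{j=1}^N b_R(x-z_j).$$

**Lemma 2.** *Let $F$ be in the domain of $H$, and put $G_i=\bar\partial_iF$. Then*
$$\|HF\|^2\ge\sum_i\Big(\sum_j\|\bar\partial_jG_i\|^2+\int V(z_i,Z)|G_i|^2e^{-\varphi}\Big).\tag{1}$$

*Proof.* In $v_R$, replace the singular term $c\log|z|^2$ by its radial mollification at scale $\delta$. This gives a smooth, compactly supported $v_R^\delta$ with $\partial\bar\partial v_R^\delta\ge-b_R$. The corresponding weights satisfy $\varphi_\delta\downarrow\varphi$. Denote their norms and Hamiltonians by $\|\cdot\|_\delta$ and $H_\delta$.

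Let $F$ first be smooth with compact support. Since $[\bar\partial_j,\bar\partial_i^*]=\partial_i\bar\partial_j\varphi_\delta$ and $\bar\partial_jG_i=\bar\partial_iG_j$,
$$\|H_\delta F\|_\delta^2=\sum_{i,j}\|\bar\partial_jG_i\|_\delta^2+\int\sum_{i,j}(\partial_i\bar\partial_j\varphi_\delta)\,G_i\overline{G_j}\,e^{-\varphi_\delta}.$$
The sum under the integral is at least
$$\sum_i|G_i|^2-\sum_{i<j}b_R(z_i-z_j)|G_i-G_j|^2=\sum_iV(z_i,Z)|G_i|^2+\sum_{i,j}b_R(z_i-z_j)G_i\overline{G_j}.$$
The last sum is nonnegative because $b$ is positive definite.

The operator $H_\delta$ is unitarily equivalent to a magnetic Schrödinger operator with smooth vector potential and bounded scalar potential. So smooth compactly supported functions form a core. As $V$ is bounded for fixed $N$, inequality (1) holds for $H_\delta$ on its whole domain.

Now let $F$ be in the domain of $H$. Put $g=(H+1)F$ and $F_\delta=(H_\delta+1)^{-1}g$. Then $F_\delta$ minimizes
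$$J_\delta(u)=\|\bar\partial u\|_\delta^2+\|u-g\|_\delta^2,$$
and $F$ minimizes the increasing limit $J$ of these functionals. We have $J_\delta(F_\delta)\le J_\delta(F)\le J(F)$. Weak compactness and lower semicontinuity of each fixed $J_{\delta_0}$, followed by $\delta_0\downarrow0$, give $\liminf J_\delta(F_\delta)\ge J(F)$. Therefore
$$\|\bar\partial(F-F_\delta)\|_\delta^2+\|F-F_\delta\|_\delta^2=J_\delta(F)-J_\delta(F_\delta)\longrightarrow0 .$$
Apply (1) to $H_\delta$ and $F_\delta$. The left side $\|g-F_\delta\|_\delta^2$ tends to $\|HF\|^2$, and the terms containing $V$ converge. The second-derivative terms pass to the limit by the same lower semicontinuity argument. ∎

Call $G$ a *test state* if $\|G\|=1$, if $\mathcal E:=\sum_j\|\bar\partial_jG\|^2$ is finite, and if $G$ has exchange sign $(-1)^M$ in $z_2,\dots,z_N$. Write $\langle\cdot\rangle$ for expectation under $|G|^2e^{-\varphi}$. We will choose $b$ and $R$ so that
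$$\mathcal E+\langle V(z_1,Z)\rangle\ge\gamma\qquad\text{for every test state.}\tag{2}$$

After relabelling and normalizing, each nonzero $G_i$ in (1) is a test state. So (2) gives
$$\|HF\|^2\ge\gamma\sum_i\|G_i\|^2=\gamma\,(F,HF).$$
Part 2 of the theorem then follows from the spectral theorem. It remains to prove (2).

## 4. A Hardy inequality for one cluster

Let $m_*=(k+1)^2$ and $\lambda_m=\kappa m(m-m_*)$. For $z\in\mathbb C^m$ write $\varrho=\max_i|z_i|$ and $|z|^2=\sum_i|z_i|^2$.

**Lemma 3.** *Let $m>m_*$, $t>0$ and $B\in\mathbb R$, with $|B|t^2\le K$. On the polydisc $\{\varrho<t\}$ let $d\mu=|\Delta|^{-2\alpha}e^{-B|z|^2}dz$. Suppose that $u,\bar\partial u\in L^2(\mu)$ and that $u$ is symmetric in some $m-1$ of the variables. Then*
$$\int(\lambda_m-2B|z|^2)(\varrho^{-3}-t^{-3})|u|^2d\mu\le3t^{-3}\!\int|u|^2d\mu+C\!\int\varrho^{-1}|\bar\partial u|^2d\mu .\tag{3}$$
*Moreover, $\int\varrho^{-3}|u|^2d\mu$ is at most $C$ times the right side of (3). The constants depend only on $k,m,K$.*

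*Proof.* Fix $r\le t$. Apply (F2) on $\{\varrho<r\}$ with weight $\alpha\log|\Delta|^2+|z|^2/r^2$, and average over permutations of the $m-1$ variables. This gives a holomorphic $g$, symmetric in those variables, such that
$$\int_{\varrho<r}|u-g|^2d\mu\le Cr^2\int_{\varrho<r}|\bar\partial u|^2d\mu .\tag{4}$$

By Lemma 1 and (F3), the homogeneous components of $g$ have degree at least $d(m-1)$. They are orthogonal for every weight invariant under $z\mapsto e^{i\theta}z$. Scaling each component gives, for $0<s<1$,
$$\int_{\varrho<sr}|g|^2d\mu\le s^{\Lambda}\int_{\varrho<r}e^{B(1-s^2)|z|^2}|g|^2d\mu,$$
where
$$\Lambda=2d(m-1)+2m-\alpha m(m-1)=\kappa(m-1)(m-m_*)+2m\ge\lambda_m+4 .$$
The last inequality uses $\kappa\le1$ and $m\ge4$. With $s=1-\xi$, Taylor expansion yields
$$\int_{\varrho<r}\big[\xi(\lambda_m+4-2B|z|^2)-1_{\{\varrho\ge sr\}}\big]|g|^2d\mu\le C\xi^2\int_{\varrho<r}|g|^2d\mu .$$

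The bracket is bounded. Replace $g$ by $u$, using (4) and
$$\big||u|^2-|g|^2\big|\le\xi^2|u|^2+2\xi^{-2}|u-g|^2.$$
Fix $\xi=\xi(k,m,K)$ so small that the terms of order $\xi^2$ total at most $\xi\int_{\varrho<r}|u|^2d\mu$. Dividing by $\xi$, we obtain
$$\int_{\varrho<r}(\lambda_m+3-2B|z|^2)|u|^2d\mu\le\frac1\xi\int_{sr\le\varrho<r}|u|^2d\mu+Cr^2\int_{\varrho<r}|\bar\partial u|^2d\mu .$$

Multiply by $3r^{-4}$ and integrate over $\tau<r<t$. Put $\varrho_\tau=\max(\varrho,\tau)$. Since $1-s^3\le3\xi$,
$$\int(\lambda_m+3-2B|z|^2)(\varrho_\tau^{-3}-t^{-3})|u|^2d\mu\le3\int\varrho_\tau^{-3}|u|^2d\mu+C\int\varrho^{-1}|\bar\partial u|^2d\mu .$$
This is (3) with $\varrho_\tau$ in place of $\varrho$ on the left.

When $\varrho/t$ is below a constant depending on $k,m,K$, we have $\lambda_m-2B|z|^2\ge\lambda_m/2>0$. Elsewhere $\varrho^{-3}\le Ct^{-3}$. Both claims follow by monotone and dominated convergence as $\tau\downarrow0$. ∎

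## 5. A local density bound

Fix a profile $b$ and $0<\varepsilon<1$. Put
$$W(x,Z)=1+R^{-2}\sum_je^{-|x-z_j|/2R},\qquad \beta=\max(V,0)+\varepsilon W .$$
Call a positive function $f$ on $X\times X^N$ *$L$-slow* if $\log f$ is $(L/R)$-Lipschitz in each of its $N+1$ arguments separately.

For the gradient in any one argument,
$$|V|+R|\nabla V|+R|\nabla W|\le C_bW\le C_b\beta/\varepsilon.\tag{5}$$
So $\beta$ is slow, with a constant depending only on $b$ and $\varepsilon$.

The next proposition says that particle density above $\beta/(\pi\kappa)$ costs energy.

**Proposition 4.** *Given $b,\varepsilon,L$, there are $C$ and $R_1$, independent of $N$ and $X$, with the following property. Let $R\ge R_1$, and let $f\le L$ be $L$-slow with $\sup_Z\int f\,dx<\infty$. Then every test state satisfies*
$$T:=\Big\langle\sum_jf(z_j,Z)\Big\rangle\le\frac{1+\varepsilon}{\pi\kappa}\,P+C\mathcal E,\qquad\text{where}\quad P:=\Big\langle\int_X f\beta\,dx\Big\rangle .$$
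*The constant $C$ does not depend on $R$.*

*Proof.* Both $T$ and $P$ are finite. Let $h$ be a large even integer, and set
$$m_0=h^3,\qquad m_1=h^7,\qquad \ell=h^2\beta^{-1/2}\le\ell_*:=h^2\varepsilon^{-1/2}.$$
We always take $R$ large in terms of $h,b,\varepsilon,L$. In particular, $R\ge10\ell_*$ and $\ell$ is $1$-Lipschitz in $x$. Also, moving $x$ by at most $2\ell_*$ changes $\log f$, $\log\beta$ and $\log\ell$ by at most $1/h$. The symbol $o(1)$ refers to $h\to\infty$ and is uniform in $N,X,f,G$ and such $R$.

Let $r_m(x,Z)$ be the distance from $x$ to the $m$-th nearest particle, with $r_m=\infty$ for $m>N$. Let $n(x,r)$ be the number of particles in the disc $D(x,r)$. Define
$$t_m=\min(r_m,\ell),\qquad Q_m=\sum_{i\le\min(m,N)}r_i^2,$$
$$w_m=t_m^{-3}-t_{m+1}^{-3}=3\int_0^\ell1_{\{n(x,r)=m\}}\frac{dr}{r^4}.$$
For a function $g(x,Z)$ write $[\![g]\!]=\langle\int f\ell g\,dx\rangle$. Thus $[\![\ell^{-3}]\!]=h^{-4}P$.

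**Step 1: applying Lemma 3.** We claim that $[\![t_m^{-3}]\!]<\infty$ for all $m\ge m_0$, and that
$$[\![(\lambda_m-2\beta Q_m)w_m]\!]\le4[\![t_m^{-3}]\!]+C\mathcal E\qquad(m_0\le m<m_1).\tag{6}$$
Both claims are trivial for $m>N$. In this step, constants may depend on $m,h,b,\varepsilon,L$.

Fix $x$ and take it as the origin. Fix a set $I$ of $m$ labels and the positions of all other particles. Let $Z^0$ be the configuration in which the particles of $I$ are placed at $x$. Denote the values of $f,\ell,\beta,V$ at $(x,Z^0)$ by $f^0,\ell^0,\beta^0,B$. Put
$$t=\min\Big(\ell^0,\ \min_{j\notin I}|z_j|\Big).$$
Then $B\le\beta^0$. By (5), $|B|t^2\le K:=C_bh^4/\varepsilon$.

Consider the polydisc $\{|z_i|<t,\ i\in I\}$. There $I$ is the set of the $m$ nearest particles, and $Q_m=|z_I|^2$. By slowness, the quantities $f,\ell,\beta,t_m,t_{m+1}$ equal $f^0,\ell^0,\beta^0,\varrho,t$ respectively, up to factors $e^{O(1/R)}$. Also $\beta Q_m=O(1)$.

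On the disc $|z|<t$, the function
$$\Phi(z)=|z|^2+\sum_{j\notin I}v_R(z-z_j)$$
is smooth. By (5),
$$\partial\bar\partial\Phi=V(z,Z^0)+mb_R(z)=B+O(\beta^0/R).$$
Solve the Dirichlet problem for the error term, and use $\beta^0t^2\le h^4$. This gives
$$\Phi=B|z|^2+2\operatorname{Re}g(z)+O(1/R)$$
with $g$ holomorphic. For $i,j\in I$, the function $v_R(z_i-z_j)-c\log|z_i-z_j|^2$ is constant up to $O(1/R)$. Now set
$$u=G\,\Delta_I^{-M}\prod_{i\in I}e^{-g(z_i)},$$
where $\Delta_I$ is the Vandermonde product of the variables in $I$. With $\mu$ as in Lemma 3,
$$|G|^2e^{-\varphi}dz_I=\text{const}\cdot e^{O(1/R)}|u|^2d\mu .$$
The same relation, with the same constant, holds between $\bar\partial_iG$ and $\bar\partial_iu$ for $i\in I$. The function $u$ is symmetric in the variables of $I\setminus\{1\}$. By (F1) and Fubini's theorem, Lemma 3 applies for almost every position of the other particles.

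Replace $B$ by $\beta^0$ in the factor $\lambda_m-2B|z|^2$ of (3), which only weakens the inequality. Multiply by $f^0\ell^0$ and by the constant above. Integrate over the other particles, sum over $I$, and integrate over $x$. For fixed $x$, the regions belonging to different $I$ are disjoint.

The derivative terms total at most $C\mathcal E$. Indeed, $f^0\ell^0\le L\ell_*$, we have $\varrho\ge|x-z_i|$ for $i\in I$, and
$$\int_{|x-z_i|<\ell_*}|x-z_i|^{-1}dx=2\pi\ell_* .$$

Outside these regions, $r_m\ge\ell^0$ almost everywhere, with $I$ the set of the $m$ nearest particles. There are two cases.

- If $r_m\ge\ell$, then $w_m=0$.
- If $r_m<\ell$, then slowness gives $\ell=\ell^0e^{O(1/R)}$. Hence $t_{m+1}=t_me^{O(1/R)}$ and $\beta Q_m=O(1)$.

Integrating the second assertion of Lemma 3 in the same way, we obtain
$$[\![t_m^{-3}]\!]\le C_m\big([\![t_{m+1}^{-3}]\!]+\mathcal E\big)\qquad(m_0\le m\le N).$$
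Since $t_{N+1}=\ell$, finiteness follows by downward induction. This argument does not need the errors $O(1/R)$ to be small.

Inequality (3) bounds the left side of (6) by
$$3[\![t_{m+1}^{-3}]\!]+O(1/R)[\![t_m^{-3}]\!]+C\mathcal E .$$
For the finitely many $m<m_1$ and large $R$, this proves (6).

**Step 2: nearest-neighbour geometry.** Let
$$S_m=\Big\langle\sum_j(f\ell/t_m)(z_j,Z)\Big\rangle,$$
which is nonincreasing in $m$. We claim that for $m\ge m_0$,
$$S_m/5\le m[\![t_m^{-3}]\!]\le mh^{-4}P+20S_m .\tag{7}$$
The function $t_m$ is $1$-Lipschitz in $x$. Write $\tau_j=t_m(z_j,Z)$.

For the lower bound, at most $m$ particles satisfy $|x-z_j|<t_m(x)$. If $|x-z_j|<\tau_j/2$, then $j$ is one of them and $t_m(x)\le3\tau_j/2$. The integral of $t_m^{-3}$ over this disc is therefore at least $2\pi/(27\tau_j)$, and $2\pi/27>1/5$.

For the upper bound, the set $\{t_m=\ell\}$ contributes at most $h^{-4}P$ to $[\![t_m^{-3}]\!]$. Elsewhere at least $m$ particles satisfy $|x-z_j|\le t_m(x)$. For each of them, $t_m(x)\ge\max(|x-z_j|,\tau_j/2)$. Finally,
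$$\int_{\mathbb C}\max(|y|,\tau/2)^{-3}dy=6\pi/\tau,$$
and $6\pi<20$. In both bounds the slack absorbs the variation of $f\ell$. This proves (7).

Put $S=S_{m_0}$ and
$$Y=h^{-4}\sum_{m_0\le m<m_1}m^2[\![w_m]\!].$$
Both are finite. Telescoping and (7) give
$$S\le5m_0\Big(\frac{h^4Y}{m_0^2}+\frac P{h^4}+\frac{20S}{m_1}\Big)=5hY+\frac{5P}h+\frac{100S}{h^4}.$$
Hence
$$S\le10h(Y+P).\tag{8}$$

**Step 3: an upper bound on $Y$.** We have
$$\sum_mQ_mw_m=3\int_0^\ell\sum_{z_j\in D(x,r)}|x-z_j|^2\,\frac{dr}{r^4}.$$
Integrate over $x$ around each particle, using $\int_{|y|<r}|y|^2dy=\pi r^4/2$ and $\beta\ell^2=h^4$. This gives
$$2\sum_m[\![\beta Q_mw_m]\!]\le(3\pi+o(1))h^4T .$$
By (7) and (8),
$$\sum_{m_0\le m<m_1}[\![t_m^{-3}]\!]\le h^3P+140S\log h=o(1)\,h^4(Y+P).$$
Also $\lambda_m=(\kappa-o(1))m^2$ for $m\ge m_0$. Summing (6) therefore gives
$$\kappa Y\le3\pi T+o(1)(T+P)+C\mathcal E.\tag{9}$$

**Step 4: an upper bound on $T$.** For nonnegative functions $g_j(Z)$, integration over $x$ around each particle gives
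$$\Big[\!\!\Big[\ell^{-2}\int_{\ell/\sqrt h}^{\ell}\ \sum_{z_j\in D(x,r)}g_j\,\frac{dr}{r^2}\Big]\!\!\Big]=(\pi+o(1))\Big\langle\sum_jf(z_j,Z)g_j\Big\rangle.\tag{10}$$
Take $g_j=1$, and split the left side according to the value of $n=n(x,r)$.

The part with $n<m_0$ is at most $m_0\sqrt h\,[\![\ell^{-3}]\!]=P/\sqrt h$.

The part with $m_0\le n<m_1$ is, by Cauchy–Schwarz, at most
$$(h^4Y/3)^{1/2}[\![\ell^{-3}]\!]^{1/2}=(YP/3)^{1/2}\le\frac{\kappa Y}6+\frac P{2\kappa}.$$

Suppose finally that $n\ge m_1$. Cut the square of side $2\ell(x)$ centred at $x$ into $h^4/4$ equal squares. Those with fewer than $m_0$ particles contain at most $m_1/4$ particles in total. So at least $3n/4$ particles of $D(x,r)$ satisfy $t_{m_0}(z_j)\le6\ell(z_j)/h^2$. Thus
$$n\le8h^{-2}\sum_{z_j\in D(x,r)}(\ell/t_{m_0})(z_j).$$
By (10) and (8), this part is $O(h^{-2})S=o(1)(Y+P)$.

Adding the three parts and using (9), we get
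$$\pi T\le\frac{\pi T}2+\frac P{2\kappa}+o(1)(T+P)+C\mathcal E .$$
Choosing $h$ large proves the proposition. ∎

## 6. A maximum principle and the proof of (2)

At constant density $\bar\rho$ we have $V=1-\pi c\bar\rho$. The bound $\pi\kappa\bar\rho\le V$ is then equivalent to $V\ge\gamma_*$. To obtain this conclusion for nonconstant densities, we choose $b$ close to a Green function.

Use the scaled variables $y=x/R$ and $y_j=z_j/R$, and let $\rho=R^{-2}\sum_j\delta_{y_j}$. Then $V=1-b*\rho$ and $W=1+e^{-|\cdot|/2}*\rho$. Once $R$ is so large that $CR^{-2}\le\varepsilon$, Proposition 4 reads
$$\Big\langle\int f\,d\rho\Big\rangle\le\frac{1+\varepsilon}{\pi\kappa}\Big\langle\int f\beta\,dy\Big\rangle+\varepsilon\mathcal E.\tag{11}$$

**Choice of the profile.** Since $\gamma<\gamma_*$, we have $c\gamma<\kappa(1-\gamma)$. So we can choose $\theta>0$ such that $a=1-\gamma-2\theta$ satisfies
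$$a>0,\qquad c(1-a+\theta)\le\kappa a.\tag{12}$$

Let $\Gamma=K_0(|y|)/2\pi$ be the Green function of $1-\nabla^2$ on the plane. Fix a smooth, radial, positive definite probability density $\eta_1$ supported in the unit disc. Put $\eta=\sigma^{-2}\eta_1(\cdot/\sigma)$ and $p=\Gamma*\eta$. For small $\sigma$,
$$p(y+y')\ge(1-\theta)p(y)\qquad\text{whenever }|y'|\le\sigma.\tag{13}$$
To see this, consider two regions.

- For $|y|\le2\sqrt\sigma$, we have $|\nabla p|\le C/\sigma$ and $p\ge C^{-1}\log(1/\sigma)$.
- For $|y|\ge2\sqrt\sigma$, the bound $|\nabla\Gamma|\le C(1+|y|^{-1})\Gamma$ gives $|\nabla p|\le C\sigma^{-1/2}p$.

Hence $\sigma\sup|\nabla\log p|\to0$ as $\sigma\to0$. Fix $\sigma$ so that (13) holds.

The function $p$ is a smooth, positive definite probability density, and $p\le C_\sigma e^{-|y|}$. Given $\varepsilon$, let $b$ be the multiple of $p(y)\eta_1(y/A)$ with integral $\pi c$. Products of positive definite functions are positive definite, so $b$ is a profile. For large $A$ we have $|b-\pi cp|\le\varepsilon e^{-|y|/2}$. Therefore
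$$|V-(1-U)|\le\varepsilon W,\qquad\text{where}\quad U=\pi c\,p*\rho.\tag{14}$$
Below, the constants $C_1,C_2,\dots$ depend only on $k,M,\theta,\sigma$. They do not depend on $\varepsilon$, $b$ or $R$.

**A rough bound.** Let $\omega(y)=e^{-|y-y_1|/4}$. Then
$$\int\omega W\,dy\le C_1\Big(1+\int\omega\,d\rho\Big).$$
Apply (11) with $f=\omega$, and use $\beta\le1+\varepsilon W$. For small $\varepsilon$, the term $\langle\int\omega\,d\rho\rangle$ on the right can be absorbed on the left. Since $W(y_1)\le1+\int\omega\,d\rho$, we conclude that
$$\langle W(y_1)\rangle+\Big\langle\int\omega W\,dy\Big\rangle\le C_2(1+\mathcal E).\tag{15}$$

**The maximum principle.** Choose a smooth convex $\Theta$ with $\Theta=0$ on $(-\infty,a]$ and $\Theta'=1$ on $[a+\theta,\infty)$. Then
$$u-a-\theta\le\Theta(u)\le\Theta'(u)(u-a).$$
Since $(1-\nabla^2)U=\pi c\,\eta*\rho$, convexity gives
$$(1-\nabla^2)\Theta(U)\le\Theta'(U)(\pi c\,\eta*\rho-a).$$
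Integrate against $\Gamma(\cdot-y_1)$. On the plane there is no boundary term, because $\Theta(U)$ has compact support. With
$$f_1=\eta*\big(\Gamma(\cdot-y_1)\,\Theta'(U)\big),$$
we obtain, for every configuration,
$$U(y_1)-a-\theta\le\pi c\int f_1\,d\rho-a\int f_1\,dy.\tag{16}$$

We have $0\le f_1\le p(\cdot-y_1)\le C_3\omega$ and $\int f_1\,dy\le1$. The gradient of $f_1$ in $y$, or in any one $y_j$, is also bounded by a constant times $\omega$. This holds because $\eta$ is smooth, $\nabla\Gamma$ is integrable and decays exponentially, $\Theta''$ is bounded, and $|\nabla_{y_j}U|\le CR^{-2}$. So $f=f_1+\varepsilon\omega$ satisfies the hypotheses of Proposition 4, with $L$ independent of $R$, $N$ and $X$.

If $f_1(y)>0$, then $U>a$ at some point within distance $\sigma$ of $y$. By (13), $U(y)\ge a-\theta$. By (14), it follows that
$$\beta\le1-a+\theta+2\varepsilon W\qquad\text{on }\{f_1>0\}.$$
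Also $\beta\le2W$ everywhere. Apply (11) to $f=f_1+\varepsilon\omega$, and use (12) and (15):
$$\pi c\Big\langle\int f_1\,d\rho\Big\rangle\le a\Big\langle\int f_1\,dy\Big\rangle+C_4\varepsilon(1+\mathcal E).$$
Together with (16), (14) and (15), this gives
$$\langle V(z_1,Z)\rangle\ge1-a-\theta-C_5\varepsilon(1+\mathcal E)=\gamma+\theta-C_5\varepsilon(1+\mathcal E).$$

Choose $\varepsilon$ small enough for (15) and so that $C_5\varepsilon\le\theta$. This fixes $b$. Then choose $R_0$ so that (11) holds, for the two functions $f$ used above, whenever $R\ge R_0$. None of these choices depends on $N$ or $X$. Since $\theta<1$, inequality (2) follows, and the theorem is proved. ∎

## References

1. N. Read, E. Rezayi, *Beyond paired quantum Hall states: parafermions and incompressible states in the first excited Landau level*, Phys. Rev. B 59 (1999).
2. G. Moore, N. Read, *Nonabelions in the fractional quantum Hall effect*, Nucl. Phys. B 360 (1991).
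3. N. Rougerie, *On the Laughlin function and its perturbations*, Séminaire Laurent Schwartz, EDP et applications (2019).
4. B. Nachtergaele, S. Warzel, A. Young, *Spectral gaps and incompressibility in a ν=1/3 fractional quantum Hall system*, Commun. Math. Phys. 383 (2021).
5. S. Warzel, A. Young, *A bulk spectral gap in the presence of edge states for a truncated pseudopotential*, Ann. Henri Poincaré 24 (2023).
6. OpenAI, *A Fock-space inequality and the Laughlin spectral gap*, preprint, github.com/openai/math (September 2026).
7. Q. Gao, *Improving the lower bound on the Laughlin gap: an SDP search*, arXiv:2610.12700.
8. M. G. Scheer, E. Khalaf, *A hierarchy of exact lower bounds on the Laughlin spectral gap*, arXiv:2610.18854.
9. A. Kitaev, *Anyons in an exactly solved model and beyond*, Ann. Phys. 321 (2006).
10. P. Caputo, *On the spectral gap of the Kac walk and other binary collision processes*, ALEA 4 (2008).
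11. S. Knabe, *Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets*, J. Stat. Phys. 52 (1988).
12. S. M. Girvin, A. H. MacDonald, M. P. A. Fisher, S.-J. Rey, J. P. Sethna, *Exactly soluble model of fractional statistics*, Phys. Rev. Lett. 65 (1990).
13. M. Greiter, F. Wilczek, *Exact solutions and the adiabatic heuristic for quantum Hall states*, Nucl. Phys. B 370 (1992).
14. T. H. Hansson, S. A. Kivelson, *Mean field theories of quantum Hall liquids justified: variations on the Greiter–Wilczek theme*, in *Frank Wilczek: 50 Years of Theoretical Physics*, World Scientific (2022).
15. B. Berndtsson, J. Ortega-Cerdà, *On interpolation and sampling in Hilbert spaces of analytic functions*, J. Reine Angew. Math. 464 (1995).
16. P. Etingof, E. Stoica, *Unitary representations of rational Cherednik algebras*, Represent. Theory 13 (2009).
17. E. H. Lieb, N. Rougerie, J. Yngvason, *Rigidity of the Laughlin liquid*, arXiv:1609.03818.
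18. J.-P. Demailly, *Complex Analytic and Differential Geometry* (2012).
19. B. Feigin, M. Jimbo, T. Miwa, E. Mukhin, *A differential ideal of symmetric polynomials generated by Jack polynomials at β=−(r−1)/(k+1)*, Int. Math. Res. Not. (2002).
20. M. Mustață, *Multiplier ideals of hyperplane arrangements*, Trans. Amer. Math. Soc. 358 (2006).
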